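# Multi-block Bregman analysis of the systematic-scan Gibbs sampler and its sharp rate for log-concave distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a universal constant, the worst-case convergence rate of the systematic-scan Gibbs sampler for strongly log-concave distributions. With $N\ge2$ blocks and condition number $\kappa\ge2$, order $\kappa\min\{\kappa,N\}\log^2(2+N/\kappa)$ sweeps halve the relative entropy, and some Gaussian targets need that many. The earlier bounds known to us for this class are polynomial in $N$. The proof treats the potential as a multi-block Bregman kernel. It shows that a sweep contracts relative entropy at least as fast as the Gauss–Seidel method contracts the optimality gap on linear tilts of the potential. The upper bound also covers separable nonsmooth terms and relatively smooth potentials whose gradients are not Lipschitz. We apply it to Bayesian regression.

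## 1. Introduction

Consider the problem of sampling from the probability measure

$$
\nu(dx)\propto e^{-U(x)}dx,\qquad U(x)=f(x)+\sum_{i=1}^N g_i(x_i),\qquad x=(x_1,\dots,x_N)\in\mathbb R^n, \tag{1.1}
$$

where $x_i\in\mathbb R^{n_i}$ and $n=\sum_i n_i$. Our main result holds under the following hypotheses.

**Assumption 1.1** (requirements for the target (1.1)).

- (A1) Each $g_i:\mathbb R^{n_i}\to\mathbb R\cup\{\infty\}$ is convex and lower semicontinuous, and its domain has nonempty interior.
- (A2) $f\in\mathcal C^1(\mathbb R^n)$, and both $f-\lambda h$ and $Lh-f$ are convex for some $0<\lambda\le L$. We put $\kappa:=L/\lambda$.
- (A3) The kernel $h$ is either $h_0:=\frac12\|\cdot\|^2$ or $h_r:=\frac12\|\cdot\|^2+\frac1{r+2}\|\cdot\|^{r+2}$ for some $r>0$.

For $h=h_0$, condition (A2) says that $f$ is $\lambda$-strongly convex with an $L$-Lipschitz gradient.

The Gibbs sampler [13] redraws one block at a time from its conditional law. The *random scan* picks the block at random. The *systematic scan*, which is the usual implementation, visits the blocks in a fixed order. Its kernel is not reversible, and understanding its speed is a long-standing problem [11]. For Gaussian targets it has the same rate as the Gauss–Seidel method [2, 14, 20]. For general strongly log-concave targets, the sharp rate of the random scan was found in [4]. To our knowledge the rate of the systematic scan has remained open, including whether the number of sweeps must grow polynomially in $N$ when $\kappa$ is bounded.

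We settle this question with an idea from optimization. Building on relative smoothness [5, 17], Ahookhosh, Hien, Gillis and Patrinos [1] measure the progress of an alternating method by the sum of the block Bregman distances between consecutive intermediate points of a cycle. Their kernel need not be separable and need only be convex in each block. We take the potential $U$ itself as such a kernel. Under a suitable coupling, the entropy dissipated by a Gibbs sweep dominates the expectation of this sum. The sampling question then reduces to a deterministic inequality, which we prove from descent inequalities alone.

### 1.1. Contribution

Let $P$ be the Markov kernel of one sweep, and define

$$
\Theta(N,\kappa):=\kappa\min\{\kappa,N\}\,\bigl(1+\lceil\log_2^+(N/\kappa)\rceil\bigr)^2,\qquad \log_2^+:=\max\{\log_2,0\}. \tag{1.2}
$$

1. (*Transfer from optimization to sampling*) Any contraction factor of the Gauss–Seidel method that is valid for all linear tilts of $U$ is an entropy contraction factor of $P$ (Theorem 2.6). Nothing is lost for Gaussian targets.
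2. (*Sharp rate*) For $h=h_0$ and every initial law $\mu$,
$$\mathrm{KL}(\mu P\,|\,\nu)\le\Bigl(1-\frac1{1+\Theta(N,\kappa)}\Bigr)\mathrm{KL}(\mu\,|\,\nu)$$
(Theorem 3.3). For all $N,\kappa\ge2$, the order of $\Theta$ cannot be improved, even asymptotically in the number of sweeps (Theorem 3.6).
3. (*Potentials without Lipschitz gradients*) For the nonseparable kernels $h_r$, the same upper bound holds with $\Theta$ multiplied by a constant that depends only on $r$.

### 1.2. Related works

The closest work is by Ascolani, Lavenant and Zanella [4]. They prove that one random-scan update contracts relative entropy by $1-1/(\kappa_*N)$, where $\kappa_*\le\kappa$ is a blockwise condition number. We borrow their use of Knothe–Rosenblatt maps, along which entropy splits into block contributions. Their argument averages over the choice of block, which a fixed order does not allow.

For the systematic scan, the comparison theorems of [9, 12] combined with [4] give an $L^2$ relaxation time of order $N^2\kappa_*$ sweeps. The conductance bounds of [15] reach beyond log-concavity but are also polynomial in the dimension. Stronger estimates are available under weak dependence between the blocks [18, 23]. In particular, Marton [18] already couples the intermediate laws of a sweep by conditional transport. We make no weak-dependence assumption. For bounded $\kappa$ we replace $N^2$ by the optimal $\log^2N$, and we obtain the bound in relative entropy. The related cyclic algorithm for mean-field variational inference is analyzed in [3].

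Several ingredients have earlier sources. Proposition 2.5(i) is a conditional form of the transport inequality with Bregman cost [6, 10]. The dyadic splitting in Lemma 3.1 is the Rademacher–Menshov device. The resulting logarithm appears for quadratic problems in [19, 21], and for nonquadratic cyclic proximal gradient steps in [8]. Cocoercivity was used for exact block minimization in [16]. We obtain (1.2) by using cocoercivity below the scale $\kappa$ and dyadic splitting above it. Our Gaussian examples interpolate between the rank-one example of Sun and Ye [22] and Toeplitz examples of the kind used by Oswald [19].

### 1.3. Organization

Section 2 proves the transfer theorem. Section 3 derives the convergence rates and the matching lower bound. Section 4 treats two regression models, and Section 5 concludes.

### 1.4. Notation

The Bregman distance of a differentiable function $u$ is $D_u(x,y):=u(x)-u(y)-\langle\nabla u(y),x-y\rangle$. The *intermediate points* of a pair $x,y\in\mathbb R^n$ are

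$$
z^i:=(y_1,\dots,y_i,x_{i+1},\dots,x_N),\qquad i=0,\dots,N.
$$

Thus $z^0=x$, $z^N=y$, and

$$
\|z^p-z^q\|^2=\sum_{p<j\le q}\|x_j-y_j\|^2\qquad(p\le q). \tag{1.3}
$$

We write $\nabla_i$ for the gradient in block $i$, $x_{(a)}$ for the $a$-th scalar coordinate, and $\partial_a$ for the derivative in that coordinate. Relative entropy is $\mathrm{KL}(\mu|\nu):=\int\log\frac{d\mu}{d\nu}\,d\mu$ if $\mu\ll\nu$, and $\infty$ otherwise. It is jointly lower semicontinuous under convergence in total variation.

## 2. Multi-block Bregman distances along a Gibbs sweep

This section does not use Assumption 1.1. As for the multi-block kernels of [1], convexity is assumed only in one block at a time.

**Definition 2.1** (admissible potential). A function $U\in\mathcal C^1(\mathbb R^n)$ is *admissible* if

1. whenever all blocks but one are fixed, $U$ is convex and $e^{-U}$ is integrable in the remaining block;
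2. $\int(1+|U|+\|x\|^2+\|\nabla U\|^2)\,e^{-U}dx<\infty$.

For any differentiable $U$ and $x,y,w\in\mathbb R^n$, set

$$
S_U(x,y):=\sum_{i=1}^N D_U(z^{i-1},z^i),\qquad
\Gamma_U(x,y,w):=U(y)-U(w)+\sum_{i=1}^N\langle\nabla_iU(z^i),w_i-y_i\rangle .
$$

For $c\in\mathbb R^n$, let $U_c:=U-\langle c,\cdot\rangle$. We call $x\mapsto y$ a *Gauss–Seidel sweep* for $U_c$ if each $y_i$ minimizes $U_c(y_1,\dots,y_{i-1},\cdot\,,x_{i+1},\dots,x_N)$.

**Proposition 2.2** (characterization of Gauss–Seidel contraction). *Let $U$ be admissible and $C\ge0$. The following are equivalent:*

- (a) *$\Gamma_U(x,y,w)\le C\,S_U(x,y)$ for all $x,y,w\in\mathbb R^n$;*
- (b) *for all $c,w\in\mathbb R^n$ and every Gauss–Seidel sweep $x\mapsto y$ for $U_c$,*
$$U_c(y)-U_c(w)\le\tfrac C{1+C}\bigl(U_c(x)-U_c(w)\bigr).$$

*Proof.* By block convexity, $x\mapsto y$ is a sweep for $U_c$ exactly when $c_i=\nabla_iU(z^i)$ for all $i$. Hence every pair $x,y$ is a sweep for exactly one $c$. For that $c$,

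$$
S_U(x,y)=U_c(x)-U_c(y),\qquad \Gamma_U(x,y,w)=U_c(y)-U_c(w), \tag{2.1}
$$

and the two inequalities are rearrangements of each other. ∎

If $U_c$ has a minimizer, the strongest case of (b) is the one in which $w$ is that minimizer. So (b) is the usual contraction of the optimality gap.

### 2.1. The Gibbs sweep and its coupling

> **Algorithm 1** (one sweep of the systematic-scan Gibbs sampler)
>
> **Input:** $x\in\mathbb R^n$.
>
> **For** $i=1,\dots,N$: draw $y_i$ from the conditional law under $\nu$ of block $i$, given that the other blocks equal $y_1,\dots,y_{i-1},x_{i+1},\dots,x_N$.
>
> **Output:** $y$, whose law is denoted by $P(x,\cdot)$.

For the target (1.1), this conditional law has density proportional to $\exp(-f(y_1,\dots,y_{i-1},\xi,x_{i+1},\dots,x_N)-g_i(\xi))$.

**Fact 2.3** (Knothe–Rosenblatt map; see [7]). *Let $p,q$ be positive Borel probability densities on $\mathbb R^n$, and fix an order of the scalar coordinates. There is a Borel map $T$ transporting $p$ to $q$ such that:*

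- (i) *$T_{(a)}$ depends only on the first $a$ coordinates, and is increasing and locally absolutely continuous in the $a$-th;*
- (ii) *$p=(q\circ T)\prod_a\partial_aT_{(a)}$ almost everywhere;*
- (iii) *if the first $b$ coordinates have the same joint law under $p$ and $q$, then $T$ leaves them unchanged.*

Here $T_{(a)}$ is a conditional distribution function of $p$ followed by the inverse of the corresponding conditional distribution function of $q$.

**Lemma 2.4** (integration by parts). *Let $U$ be admissible. Let $Z$ have law $\phi\nu$, where $\phi$ is bounded and does not depend on coordinate $a$. Let $\tau:\mathbb R^n\to\mathbb R$ be Borel, increasing and locally absolutely continuous in coordinate $a$, with $\mathbb E\,\tau(Z)^2<\infty$. Then*

$$
\mathbb E[\partial_a\tau(Z)-1]=\mathbb E\bigl[\partial_aU(Z)\,(\tau(Z)-Z_{(a)})\bigr].
$$

*Proof.* Put $v(x):=(\tau(x)-x_{(a)})\phi(x)e^{-U(x)}$. By the Cauchy–Schwarz inequality, $v$ and $v\,\partial_aU$ are integrable on $\mathbb R^n$. Hence they are integrable on almost every line parallel to the $a$-th axis. On such a line $v$ is locally absolutely continuous, and

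$$
\partial_av=(\partial_a\tau-1)\phi e^{-U}-v\,\partial_aU .
$$

Since $v$ is integrable, there are intervals increasing to the whole line at whose endpoints $v$ tends to zero. Integrate over these intervals and pass to the limit, using monotone convergence for the term containing $\partial_a\tau\ge0$. Integration over the other coordinates gives the claim. ∎

The next result is the sampling counterpart of the sufficient decrease condition in [1]. The same coupling also bounds the entropy that remains after the sweep.

**Proposition 2.5** (sufficient decrease and gap bound). *Let $U$ be admissible, and let $d\mu/d\nu$ be bounded above and away from zero. There are random vectors $X\sim\mu$, $Y\sim\mu P$ and $W\sim\nu$ on one probability space such that:*

- (i) $\mathbb E\,S_U(X,Y)\le\mathrm{KL}(\mu|\nu)-\mathrm{KL}(\mu P|\nu)$;
- (ii) $\mathrm{KL}(\mu P|\nu)\le\mathbb E\,\Gamma_U(X,Y,W)$.

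*Proof.* Let $\mu^i=\phi_i\nu$ be the law after the first $i$ updates, so that $\mu^0=\mu$ and $\mu^N=\mu P$. The function $\phi_i$ is the conditional $\nu$-average of $\phi_{i-1}$ over block $i$. It therefore does not depend on block $i$, and it has the same positive lower and upper bounds as $\phi_0$. Together with admissibility, these bounds make all the expectations below finite.

*The coupling.* Let $R^i$ be the map of Fact 2.3 from $\mu^i$ to $\mu^{i-1}$, for an order in which block $i$ comes last. These two laws have the same marginal on the other blocks, so $R^i$ changes only block $i$. Let $T$ be the map from $\mu^N$ to $\nu$ for the natural order of the blocks. Draw $Y\sim\mu^N$ and define

$$
Z^N:=Y,\qquad Z^{i-1}:=R^i(Z^i)\quad(i=N,\dots,1),\qquad X:=Z^0,\qquad W:=T(Y).
$$

Then $Z^i\sim\mu^i$, and $Z^0,\dots,Z^N$ are the intermediate points of the pair $X,Y$. In general, $(X,Y)$ is not a transition of the Markov chain.

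*Proof of (i).* By Fact 2.3(ii) and $\log t\le t-1$, almost surely

$$
\log\phi_{i-1}(Z^{i-1})-\log\phi_i(Z^i)\ge U(Z^{i-1})-U(Z^i)-\sum_{a\in\text{block }i}\bigl(\partial_aR^i_{(a)}(Z^i)-1\bigr).
$$

By Lemma 2.4, the last sum has the same expectation as $\langle\nabla_iU(Z^i),X_i-Y_i\rangle$. Hence

$$
\mathrm{KL}(\mu^{i-1}|\nu)-\mathrm{KL}(\mu^i|\nu)\ge\mathbb E\,D_U(Z^{i-1},Z^i).
$$

Summation over $i$ gives (i).

*Proof of (ii).* In the same way,

$$
\log\phi_N(Y)\le U(Y)-U(W)+\sum_{a=1}^n\bigl(\partial_aT_{(a)}(Y)-1\bigr). \tag{2.2}
$$

Let $a$ belong to block $i$. The functions $T_{(a)}$ and $\partial_aT_{(a)}$ depend only on the first $i$ blocks, where $Y$ and $Z^i$ agree. We may therefore apply Lemma 2.4 at $Z^i$:

$$
\mathbb E[\partial_aT_{(a)}(Y)-1]=\mathbb E[\partial_aT_{(a)}(Z^i)-1]=\mathbb E\bigl[\partial_aU(Z^i)(W_{(a)}-Y_{(a)})\bigr].
$$

Taking expectations in (2.2) gives (ii). ∎

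**Theorem 2.6** (transfer from Gauss–Seidel to Gibbs). *Let $U$ be admissible and satisfy the equivalent conditions of Proposition 2.2. Then, for every $\mu$ with $\mathrm{KL}(\mu|\nu)<\infty$,*

$$
\mathrm{KL}(\mu P|\nu)\le\frac C{1+C}\,\mathrm{KL}(\mu|\nu).
$$

*Proof.* If $\phi=d\mu/d\nu$ is bounded above and away from zero, Proposition 2.5 gives

$$
\mathrm{KL}(\mu P|\nu)\le\mathbb E\,\Gamma_U\le C\,\mathbb E\,S_U\le C\bigl(\mathrm{KL}(\mu|\nu)-\mathrm{KL}(\mu P|\nu)\bigr).
$$

In general, let $\mu_j$ have $\nu$-density proportional to $\max\{1/j,\min\{\phi,j\}\}$. By dominated convergence, $\mathrm{KL}(\mu_j|\nu)\to\mathrm{KL}(\mu|\nu)$ and $\mu_j\to\mu$ in total variation. Then $\mu_jP\to\mu P$ in total variation, and lower semicontinuity completes the proof. ∎

**Remark 2.7** (Gaussian targets). Let $U(x)=\frac12\langle x,Ax\rangle$ with $A\succ0$, and let $B$ be the linear map given by a Gauss–Seidel sweep for $U$. Algorithm 1 returns $Bx$ plus a noise whose law does not depend on $x$. Write $\nu_x$ for the translate of $\nu$ by $x$. Since $\nu P=\nu$,

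$$
\nu_xP=\nu_{Bx},\qquad \mathrm{KL}(\nu_x|\nu)=U(x). \tag{2.3}
$$

Every tilt of $U$ is a translate of $U$ plus a constant. Thus Theorem 2.6 gives the exact entropy contraction factor, namely $\max_{x\ne0}U(Bx)/U(x)$.

## 3. Convergence rate of the systematic scan

It remains to verify condition (a) of Proposition 2.2. Suppose for now that the $g_i$ are differentiable, and define the *residual* of a pair $x,y$ by

$$
e:=\bigl(\nabla_if(z^i)-\nabla_if(y)\bigr)_{i=1}^N .
$$

The points $z^i$ and $y$ share their $i$-th block, so $\nabla_iU(z^i)-\nabla_iU(y)=e_i$. Consequently,

$$
\Gamma_U(x,y,w)=\langle e,w-y\rangle-D_U(w,y). \tag{3.1}
$$

**Lemma 3.1** (residual bound). *Let $f\in\mathcal C^1(\mathbb R^n)$ be convex, let $x\ne y$, and let $\Lambda>0$. Suppose that $D_f(u,v)\le\frac\Lambda2\|u-v\|^2$ for all $u,v$ in the closed ball with center $y$ and radius $2\|x-y\|$.*

- (i) *For every integer $b\in\{1,\dots,N\}$,*
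$$\|e\|\le\sqrt{2\Lambda(b-1)S_f(x,y)}+\Lambda\lceil\log_2(N/b)\rceil\,\|x-y\|.$$
- (ii) *If also $S_f(x,y)\ge\frac\sigma2\|x-y\|^2$ with $0<\sigma\le\Lambda$, then $\|e\|^2\le2\sigma\,\Theta(N,\Lambda/\sigma)\,S_f(x,y)$.*

*Proof.* Let $u,v$ be intermediate points and put $d:=\nabla f(u)-\nabla f(v)$. For $\|\xi\|\le\|x-y\|$,

$$
0\le D_f(u-\xi,v)=D_f(u,v)+D_f(u-\xi,u)-\langle d,\xi\rangle\le D_f(u,v)+\tfrac\Lambda2\|\xi\|^2-\langle d,\xi\rangle .
$$

Taking $\xi$ in the direction of $d$ with length $\|u-v\|$ gives the first inequality below. That inequality permits the choice $\xi=d/\Lambda$, which gives the second:

$$
\|\nabla f(u)-\nabla f(v)\|\le\Lambda\|u-v\|,\qquad\|\nabla f(u)-\nabla f(v)\|^2\le2\Lambda D_f(u,v). \tag{3.2}
$$

Put $m:=\lceil\log_2(N/b)\rceil$. For $\ell=0,\dots,m$, divide $\{1,\dots,N\}$ into consecutive groups of length $2^\ell b$, the last of which may be shorter. Let $t_\ell(i)$ be the largest index in the level-$\ell$ group of $i$. Since $t_m(i)=N$, we have $e=\bar e+\sum_{\ell=0}^{m-1}e^\ell$, where

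$$
\bar e_i:=\nabla_if(z^i)-\nabla_if(z^{t_0(i)}),\qquad e^\ell_i:=\nabla_if(z^{t_\ell(i)})-\nabla_if(z^{t_{\ell+1}(i)}).
$$

A group of level $\ell+1$ consists of one or two groups of level $\ell$, and $e^\ell$ vanishes on the last of them. If there are two, then $(t_\ell(i),t_{\ell+1}(i))$ is a constant pair $(p,q)$ on the first. Its contribution to $\|e^\ell\|^2$ is at most $\|\nabla f(z^p)-\nabla f(z^q)\|^2\le\Lambda^2\|z^p-z^q\|^2$. The intervals $(p,q]$ arising at a given level are disjoint, so (1.3) yields $\|e^\ell\|\le\Lambda\|x-y\|$.

Next, $\bar e_i$ is the sum of the at most $b-1$ increments $\nabla_if(z^{j-1})-\nabla_if(z^j)$ with $i<j\le t_0(i)$. By the Cauchy–Schwarz inequality and (3.2),

$$
\|\bar e\|^2\le(b-1)\sum_{j=1}^N\|\nabla f(z^{j-1})-\nabla f(z^j)\|^2\le2\Lambda(b-1)S_f(x,y).
$$

This proves (i).

For (ii), put $K:=\Lambda/\sigma$. Part (i) gives

$$
\|e\|\le\Bigl(\sqrt{K(b-1)}+K\lceil\log_2(N/b)\rceil\Bigr)\sqrt{2\sigma S_f(x,y)} .
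$$

Choose $b=N$ if $N\le K$, and $b=\lceil K\rceil$ otherwise. ∎

The curvature of $h_r$ changes during a sweep. The next lemma shows that the sum of the block distances still reflects the largest curvature encountered.

**Lemma 3.2** (block distances of the power kernels). *Let $h=h_r$ with $r>0$, and let $\omega(t):=1+t^r$. For all $u,v,x,y\in\mathbb R^n$:*

- (i) $D_h(u,v)\ge\frac{8^{-r}}9\,\omega(\|v\|+\|u-v\|)\,\|u-v\|^2$;
- (ii) $S_h(x,y)\ge\frac{80^{-r}}{12}\,\omega(\|y\|+\|x-y\|)\,\|x-y\|^2$.

*Proof.* Direct computation gives

$$
\omega(\|v\|)I\preceq\nabla^2h(v)\preceq(r+1)\,\omega(\|v\|)I,\qquad \omega(ct)\le c^r\omega(t)\quad(c\ge1). \tag{3.3}
$$

(i) By Taylor's formula, $D_h(u,v)\ge\|u-v\|^2\int_0^1(1-t)\,\omega(\|v+t(u-v)\|)\,dt$. Let $s:=\|v\|+\|u-v\|$. If $\|v\|\ge s/4$, then $\|v+t(u-v)\|\ge s/8$ for $t\in[0,\frac18]$. Otherwise the same bound holds for $t\in[\frac12,1]$. The integral of $1-t$ over either interval exceeds $\frac19$.

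(ii) Let $\delta:=\|x-y\|$ and $s:=\|y\|+\delta$. Call $i$ *central* if $\|z^i\|+\|x_i-y_i\|<s/10$. Suppose that central indices exist, and let $p$ and $q$ be the smallest and the largest. Then $\|y\|\le\|z^q\|+\delta<s/10+\delta$, so $s<20\delta/9$. Both $z^{p-1}$ and $z^q$ have norm below $s/10$, and (1.3) gives

$$
\sum_{j=p}^q\|x_j-y_j\|^2=\|z^{p-1}-z^q\|^2<(s/5)^2<\delta^2/4 .
$$

In every case, the noncentral indices therefore carry at least $\frac34$ of $\delta^2$. Apply (i) to $D_h(z^{i-1},z^i)$ for those indices and add. ∎

**Theorem 3.3** (entropy contraction). *Let Assumption 1.1 hold with $h=h_r$, $r\ge0$. Put $c_0:=1$, and $c_r:=72(r+1)^2160^{2r}$ for $r>0$. Then, for every probability measure $\mu$,*

$$
\mathrm{KL}(\mu P|\nu)\le\Bigl(1-\frac1{1+c_r\Theta(N,\kappa)}\Bigr)\mathrm{KL}(\mu|\nu).
$$

*Proof.* We may assume that $\mathrm{KL}(\mu|\nu)<\infty$.

*Step 1: each $g_i$ is finite and has a Lipschitz gradient.* The potential $U$ is strongly convex and grows polynomially. By convexity its gradient also grows polynomially, so $U$ is admissible. Moreover, $D_U\ge D_f\ge\lambda D_h$ and $S_U\ge S_f\ge\lambda S_h$. By Theorem 2.6, it suffices to show that $\Gamma_U\le c_r\Theta(N,\kappa)S_f$. If $x=y$, then $e=0$ and this follows from (3.1). Let $\delta:=\|x-y\|>0$.

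For $r=0$, Lemma 3.1(ii) applies with $\Lambda=L$ and $\sigma=\lambda$. By (3.1),

$$
\Gamma_U\le\langle e,w-y\rangle-\tfrac\lambda2\|w-y\|^2\le\frac{\|e\|^2}{2\lambda}\le\Theta(N,\kappa)\,S_f .
$$

For $r>0$, put

$$
s:=\|y\|+\delta,\qquad\Lambda:=2^r(r+1)L\,\omega(s),\qquad\sigma:=\tfrac16\,80^{-r}\lambda\,\omega(s).
$$

Points in the ball of Lemma 3.1 have norm at most $2s$. Its hypotheses therefore follow from (3.3) and Lemma 3.2(ii). We obtain $\|e\|^2\le2\sigma\Theta'S_f$, where $\Theta':=\Theta(N,\Lambda/\sigma)\ge1$. There are two cases.

- If $\|w-y\|\ge\delta$, Lemma 3.2(i) gives $D_U(w,y)\ge\frac\sigma2\|w-y\|^2$. Hence $\Gamma_U\le\|e\|^2/(2\sigma)\le\Theta'S_f$.
- If $\|w-y\|<\delta$, then $\Gamma_U\le\|e\|\delta\le\sqrt{2\sigma\Theta'S_f}\sqrt{2S_f/\sigma}\le2\Theta'S_f$.

Finally, $\Lambda/\sigma=6(r+1)160^r\kappa$, and (1.2) shows that $\Theta(N,t\kappa)\le t^2\Theta(N,\kappa)$ for $t\ge1$. Thus $2\Theta'\le c_r\Theta(N,\kappa)$.

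*Step 2: general $g_i$.* Replace each $g_i$ by its Moreau envelope $g_i^\varepsilon$, $0<\varepsilon\le1$. The envelopes are convex, have Lipschitz gradients, and increase pointwise to $g_i$ as $\varepsilon\downarrow0$. Denote the resulting potential, target and kernel by $U_\varepsilon$, $\nu_\varepsilon$ and $P_\varepsilon$.

By dominated convergence, the normalizing constants of $\nu_\varepsilon$ and of all its block conditionals converge to those for $\nu$, which are positive by (A1). So the target densities and the transition densities converge pointwise. Scheffé's lemma gives $\nu_\varepsilon\to\nu$ and $\mu P_\varepsilon\to\mu P$ in total variation. Since $U_\varepsilon\le U$,

$$
\mathrm{KL}(\mu|\nu_\varepsilon)\le\mathrm{KL}(\mu|\nu)+\log\frac{\int e^{-U_\varepsilon}}{\int e^{-U}},
$$

and the last term tends to zero. Apply Step 1 to $U_\varepsilon$ and use joint lower semicontinuity. ∎

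Assumption 1.1 does not depend on the order of the blocks. The bound therefore remains valid when the order changes from one sweep to the next.

### 3.1. Blockwise constants and sweep complexity

The first consequence assumes smoothness only in the multi-block sense of [1]. This is the setting of [4].

**Corollary 3.4** (blockwise condition number). *Let (A1) hold and let $f\in\mathcal C^1(\mathbb R^n)$. Suppose that there are $L_i>0$ with $D_f(u,v)\le\frac{L_i}2\|u-v\|^2$ whenever $u$ and $v$ differ only in block $i$. Suppose also that $f-\frac1{2\kappa_*}\sum_iL_i\|x_i\|^2$ is convex for some $\kappa_*\ge1$. Then*

$$
\mathrm{KL}(\mu P|\nu)\le\Bigl(1-\frac1{1+N^2\kappa_*}\Bigr)\mathrm{KL}(\mu|\nu).
$$

*Proof.* Rescaling the blocks commutes with Algorithm 1 and preserves relative entropy, so we may take all $L_i=1$. Write $u-v=\sum_id^i$, with $d^i$ supported on block $i$. By convexity,

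$$
D_f(u,v)\le\frac1N\sum_iD_f(v+Nd^i,v)\le\frac N2\|u-v\|^2 .
$$

Thus (A2) holds with $h=h_0$ and $\kappa=N\kappa_*\ge N$. In this range $\Theta(N,\kappa)=N^2\kappa_*$. ∎

The second consequence shows that no warm start is needed.

**Corollary 3.5** (sweep complexity from a point). *Let Assumption 1.1 hold with $h=h_0$ and all $g_i=0$. For every $x\in\mathbb R^n$ and $k\ge0$,*

$$
\mathrm{KL}(\delta_xP^{k+1}|\nu)\le\exp\Bigl(-\frac k{1+\Theta(N,\kappa)}\Bigr)\Bigl(U(x)-\min U+\frac n2\log\kappa\Bigr).
$$

*Proof.* Apply the descent inequality at the minimizer of $U$ over block $i$. It shows that the normalizing constant of the $i$-th conditional in Algorithm 1 is at least $(2\pi/L)^{n_i/2}e^{-U(z^{i-1})}$. The density of $P(x,\cdot)$ at $y$ is therefore at most

$$
\prod_{i=1}^N\Bigl(\frac L{2\pi}\Bigr)^{n_i/2}e^{U(z^{i-1})-U(z^i)}=\Bigl(\frac L{2\pi}\Bigr)^{n/2}e^{U(x)-U(y)} .
$$

Strong convexity gives $\int e^{-U}\le(2\pi/\lambda)^{n/2}e^{-\min U}$. Hence $\delta_xP\le\kappa^{n/2}e^{U(x)-\min U}\nu$. Now apply Theorem 3.3 $k$ times. ∎

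### 3.2. Sharpness of the rate

**Theorem 3.6** (matching lower bound). *There is a universal $c>0$ with the following property. For all $N\ge2$ and $\kappa\ge2$, there are a Gaussian measure $\nu$ on $(\mathbb R^2)^N$, a translate $\mu\ne\nu$ of it, and $q\in(0,1)$ such that*

$$
\mathrm{KL}(\mu P^k|\nu)=q^k\,\mathrm{KL}(\mu|\nu)\quad\text{for all }k\ge0,\qquad q\ge1-\frac1{1+c\,\Theta(N,\kappa)} .
$$

*The precision matrix of $\nu$ has spectrum in $[1,\kappa]$. Its diagonal blocks are of the form $\alpha_jI_2$ with $\alpha_j\le2\max\{1,\kappa/N\}$.*

*Proof.* Identify $\mathbb R^2$ with $\mathbb C$, and take $U(x)=\frac12x^*Ax$ with $A$ Hermitian and positive definite. A Gauss–Seidel sweep solves $(Az^j)_j=0$ for each $j$, so its map $B$ is complex linear. If $Bx=\zeta x$ with $x\neq0$, then (2.3) gives the stated identity with $\mu=\nu_x$ and $q=|\zeta|^2$. We must arrange that $q/(1-q)\ge c\,\Theta(N,\kappa)$.

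Put $M:=\max\{1,\lfloor N/\kappa\rfloor\}\le N/2$ and $H:=\sum_{m=1}^M1/m$. Since $1+\lceil\log_2^+(N/\kappa)\rceil\le2+\log_2(M+1)\le4H$,

$$
\Theta(N,\kappa)\le16\,\kappa\min\{\kappa,N\}\,H^2 . \tag{3.4}
$$

*Case 1: $\kappa H<288$.* Here $\Theta(N,\kappa)\le16\cdot288^2$. Let $A$ be the direct sum of $\frac12\begin{pmatrix}3&1\\1&3\end{pmatrix}$ and an identity matrix. Its spectrum lies in $[1,2]$. The vector $x=(1,-\frac13,0,\dots,0)$ satisfies $Bx=x/9$. Thus $q=1/81$, which suffices for a small universal $c$.

*Case 2: $\kappa H\ge288$.* Put $\beta:=\kappa-1\ge\kappa/2$ and

$$
A_{jl}:=\delta_{jl}+\frac\beta N\sum_{m=1}^Me^{2\pi\mathrm im(j-l)/N}.
$$

This is the identity plus $\beta$ times an orthogonal projection, so its spectrum is $\{1,\kappa\}$. Every diagonal entry equals

$$
\alpha:=1+\beta M/N\le2\max\{1,\kappa/N\}=2\kappa/\min\{\kappa,N\}.
$$

For $s\in\mathbb C$ with $|s|\le1$, try $x_l:=e^{-sl/N}$ and $y:=e^{-s}x$. The $l$-th entry of $z^j$ is then $y_je^{st/N}$, where $t\in\{0,\dots,N-1\}$ and $t\equiv j-l\pmod N$. Summing geometric series gives

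$$
(Az^j)_j=y_j\bigl(1-\beta(e^s-1)F(s)\bigr),\qquad F(s):=\frac1N\sum_{m=1}^M\frac1{1-e^{(2\pi\mathrm im+s)/N}} .
$$

Hence $Bx=e^{-s}x$ whenever $\beta(e^s-1)F(s)=1$. We now find a small root of this equation.

The $m$-th term of $F(0)$ is $\frac1{2N}(1+\mathrm i\cot\frac{\pi m}N)$. It lies in the closed first quadrant and has modulus at least $\frac1{2\pi m}$. Therefore

$$
|F(0)|\ge\frac H{2\sqrt2\,\pi}\ge\frac H9 .
$$

For $|s|\le1$, the inequality $|\sinh(a+\mathrm ib)|\ge|\sin b|$ gives

$$
\Bigl|\sinh\frac{2\pi\mathrm im+s}{2N}\Bigr|\ge\sin\frac{\pi m}N-\frac1{2N}\ge\frac{3m}{2N}.
$$

So $F$ is holomorphic on a neighborhood of the closed unit disc, and on that disc

$$
|F'(s)|\le\sum_{m=1}^M\frac1{4N^2}\Bigl|\sinh\frac{2\pi\mathrm im+s}{2N}\Bigr|^{-2}\le\sum_{m\ge1}\frac1{9m^2}<\frac15 .
$$

It follows that $|F(s)/F(0)-1|\le2|s|$. We also have $|(e^s-1)/s-1|\le|s|$.

Let $\rho:=2/(\beta|F(0)|)\le36/(\kappa H)\le\frac18$. On the circle $|s|=\rho$,

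$$
\bigl|\beta(e^s-1)F(s)-\beta F(0)s\bigr|\le2\bigl((1+\rho)(1+2\rho)-1\bigr)<1\le|\beta F(0)s-1| .
$$

The function $\beta F(0)s-1$ has a zero inside the circle. By Rouché's theorem, so does $\beta(e^s-1)F(s)-1$. This root $s$ is nonzero and satisfies $0<|e^s-1|\le2\rho\le72/(\kappa H)$.

For this root, $x-y=(e^s-1)y$. By (2.1) and $A\succeq I$,

$$
0<U(x)-U(y)=\tfrac\alpha2\|x-y\|^2\le\alpha|e^s-1|^2\,U(y).
$$

Since $q=U(y)/U(x)$, inequality (3.4) yields

$$
\frac q{1-q}\ge\frac{\kappa^2H^2}{72^2\,\alpha}\ge\frac{\Theta(N,\kappa)}{32\cdot72^2}. \qquad∎
$$

**Remark 3.7** (scalar blocks and blockwise constants). The two coordinates in each block of these examples are conditionally independent given the other blocks. So $P$ is also the single-site systematic scan on $2N$ real coordinates. Taking $\kappa=N\kappa_*/2$ shows that the order $N^2\kappa_*$ in Corollary 3.4 is optimal for every $\kappa_*\ge2$.

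### 3.3. Convergence rate without strong convexity

**Theorem 3.8** (sublinear rate). *Let $U$ be convex with an $L$-Lipschitz gradient, and let $e^{-U}$ be integrable. Let $V$ be the trace of the covariance matrix of $\nu$. If $\mu\le M\nu$, then for all $k\ge0$,*

$$
\mathrm{KL}(\mu P^k|\nu)\le\frac{\max\{\log M,\,16LNMV\}}{k+1}.
$$

*Proof.* The potential grows at least linearly and at most quadratically, so it is admissible. Replacing $\mu$ by $(1-\varepsilon)\mu+\varepsilon\nu$ and using lower semicontinuity, we may assume that $d\mu/d\nu$ is bounded away from zero.

Put $K_k:=\mathrm{KL}(\mu P^k|\nu)$, and apply Proposition 2.5 to $\mu P^k$. Since $\mu P^{k+1}\le M\nu$, we have $\mathbb E\|W-Y\|^2\le(1+\sqrt M)^2V\le4MV$. Lemma 3.1(i) with $b=N$ gives $\|e\|^2\le2LNS_U$. By (3.1) and the Cauchy–Schwarz inequality,

$$
K_{k+1}^2\le8LNMV\,(K_k-K_{k+1}).
$$

Let $Q:=\max\{\log M,16LNMV\}$, so that $K_0\le Q$. If $K_k\le Q/(k+1)$ and $K_{k+1}>Q/(k+2)$, the last display gives $Q<8LNMV\frac{k+2}{k+1}\le Q$, which is impossible. The claim follows by induction. ∎

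## 4. Application to Bayesian regression

Let $G\in\mathbb R^{m\times N}$ be a design matrix with rows $a_1,\dots,a_m$ and operator norm $\|G\|$. Each regression coefficient forms one block.

### 4.1. Logistic regression

With labels $b_j\in\{-1,1\}$ and prior $\mathcal N(0,\tau^2I)$, the posterior has potential

$$
U(x)=\sum_{j=1}^m\log\bigl(1+e^{-b_j\langle a_j,x\rangle}\bigr)+\frac{\|x\|^2}{2\tau^2}.
$$

**Proposition 4.1** (mixing time for logistic regression). *Let $\kappa:=1+\tau^2\|G\|^2/4$ and $\varepsilon\in(0,\frac12)$. Started at the origin, the systematic scan is within $\varepsilon$ of the posterior in total variation after*

$$
1+\Bigl\lceil(1+\Theta(N,\kappa))\,\log\frac{2m\log2+N\log\kappa}{4\varepsilon^2}\Bigr\rceil
$$

*sweeps.*

*Proof.* The logistic loss has second derivative in $[0,\frac14]$, so (A2) holds with $h=h_0$ and the stated $\kappa$. Also $U\ge0$ and $U(0)=m\log2$. Apply Corollary 3.5 and Pinsker's inequality. ∎

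If $\tau\|G\|$ is bounded and $m$ is polynomial in $N$, this is $O(\log^2N\,\log(N/\varepsilon))$ sweeps, with no sparsity assumption on $G$. Adding an $\ell_1$ penalty or sign constraints leaves the contraction factor of Theorem 3.3 unchanged.

### 4.2. Regression with quartic losses

**Proposition 4.2** (a posterior without a Lipschitz gradient). *Let $b_j\in\mathbb R$ and*

$$
U(x)=\tfrac14\sum_{j=1}^m(\langle a_j,x\rangle-b_j)^4+\tfrac12\|x\|^2+\tfrac14\|x\|^4 .
$$

*Then Theorem 3.3 applies with $r=2$ and $\kappa=1+3\|G\|^2\max_j(\|a_j\|^2+b_j^2)$.*

*Proof.* We have $(\langle a_j,x\rangle-b_j)^2\le(\|a_j\|^2+b_j^2)(1+\|x\|^2)$. The Hessian $3\sum_j(\langle a_j,x\rangle-b_j)^2a_ja_j^\top$ of the loss therefore lies between $0$ and $(\kappa-1)(1+\|x\|^2)I$. By (3.3), both $U-h_2$ and $\kappa h_2-U$ are convex. ∎

## 5. Conclusion

Using the potential as a multi-block kernel reduces entropy contraction of the systematic-scan Gibbs sampler to a deterministic inequality for Gauss–Seidel sweeps. For smooth strongly log-concave targets, this identifies the worst-case number of sweeps needed to halve the relative entropy as $\kappa\min\{\kappa,N\}\log^2(2+N/\kappa)$, up to a universal factor. Gaussian targets attain that order.

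Our results assume exact sampling from the block conditionals. The lower bound concerns the kernel $h_0$, and the constants $c_r$ for $r>0$ have not been optimized. We leave open whether a similar transfer holds for systematic Metropolis-within-Gibbs updates.

## References

1. M. Ahookhosh, L. T. K. Hien, N. Gillis and P. Patrinos. Multi-block Bregman proximal alternating linearized minimization and its application to orthogonal nonnegative matrix factorization. arXiv:1908.01402, 2019.
2. Y. Amit. On rates of convergence of stochastic relaxation for Gaussian and non-Gaussian distributions. *J. Multivariate Anal.* 38, 1991.
3. M. Arnese and D. Lacker. Convergence of coordinate ascent variational inference for log-concave measures via optimal transport. arXiv:2404.08792, 2024.
4. F. Ascolani, H. Lavenant and G. Zanella. Entropy contraction of the Gibbs sampler under log-concavity. arXiv:2410.00858, 2024.
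5. H. H. Bauschke, J. Bolte and M. Teboulle. A descent lemma beyond Lipschitz gradient continuity: first-order methods revisited and applications. *Math. Oper. Res.* 42, 2017.
6. S. G. Bobkov and M. Ledoux. From Brunn–Minkowski to Brascamp–Lieb and to logarithmic Sobolev inequalities. *Geom. Funct. Anal.* 10, 2000.
7. V. I. Bogachev, A. V. Kolesnikov and K. V. Medvedev. Triangular transformations of measures. *Sb. Math.* 196, 2005.
8. Y. K. Cheung and R. Cole. A unified approach to analyzing asynchronous coordinate descent and tatonnement. arXiv:1612.09171, 2016.
9. I. Chlebicka, K. Łatuszyński and B. Miasojedow. Solidarity of Gibbs samplers: the spectral gap. arXiv:2304.02109, 2023.
10. D. Cordero-Erausquin. Transport inequalities for log-concave measures, quantitative forms, and applications. *Canad. J. Math.* 69, 2017.
11. P. Diaconis. Some things we've learned (about Markov chain Monte Carlo). *Bernoulli* 19, 2013.
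12. J. Gaitonde and E. Mossel. Comparison theorems for the mixing times of systematic and random scan dynamics. arXiv:2410.11136, 2024.
13. S. Geman and D. Geman. Stochastic relaxation, Gibbs distributions, and the Bayesian restoration of images. *IEEE Trans. Pattern Anal. Mach. Intell.* 6, 1984.
14. J. Goodman and A. D. Sokal. Multigrid Monte Carlo method. Conceptual foundations. *Phys. Rev. D* 40, 1989.
15. A. Goyal, G. Deligiannidis and N. Kantas. Mixing time bounds for the Gibbs sampler under isoperimetry. arXiv preprint, 2025.
16. M. Hong, X. Wang, M. Razaviyayn and Z.-Q. Luo. Iteration complexity analysis of block coordinate descent methods. *Math. Program.* 163, 2017.
17. H. Lu, R. M. Freund and Y. Nesterov. Relatively smooth convex optimization by first-order methods, and applications. *SIAM J. Optim.* 28, 2018.
18. K. Marton. An inequality for relative entropy and logarithmic Sobolev inequalities in Euclidean spaces. *J. Funct. Anal.* 264, 2013.
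19. P. Oswald. On the convergence rate of SOR: a worst case estimate. *Computing* 52, 1994.
20. G. O. Roberts and S. K. Sahu. Updating schemes, correlation structure, blocking and parameterization for the Gibbs sampler. *J. R. Stat. Soc. Ser. B* 59, 1997.
21. R. Sun and M. Hong. Improved iteration complexity bounds of cyclic block coordinate descent for convex problems. *Advances in Neural Information Processing Systems* 28, 2015.
22. R. Sun and Y. Ye. Worst-case complexity of cyclic coordinate descent: $O(n^2)$ gap with randomized version. *Math. Program.* 185, 2021.
23. N.-Y. Wang and L. Wu. Convergence rate and concentration inequalities for Gibbs sampling in high dimension. *Bernoulli* 20, 2014.
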